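\documentclass[11pt]{article}
\usepackage{mathtools,amssymb,amsthm,mathpazo,enumitem}
\usepackage[left=1in,right=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{noitemsep,label=(\alph*)}
\setlist[itemize]{noitemsep}
\numberwithin{equation}{subsection}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem*{notation*}{Notation}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}^\infty}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\Cl}{\mathrm{Cl}}
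\newcommand{\TC}{\mathrm{TC}}
\newcommand{\TR}{\mathrm{TR}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\trf}{\mathrm{trf}}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\stmod}{stmod}

\title{Growth and structure of the higher K-groups\\ of integral group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analogue of Quillen's theorem on the Krull dimension of group cohomology for the algebraic K-theory of $\Z G$, where $G$ is an arbitrary finite group. If $G$ has $p$-rank $r\geq1$, then the dimension of $\K_n(\Z G)/p$ and the length of the $p$-part of $\SK_n(\Z G)$ grow like $n^r$. We also compare the $p$-adic K-groups of $\Z_pG$ and $\Q_pG$. The comparison map is split surjective in all large even degrees, and it is surjective in all large degrees exactly when $G$ has no element of order $p^2$. The proofs use the ring structure on the K-theory of the stable category of lattices, together with trace methods. For odd $p$ and elementary abelian Sylow $p$-subgroups, we calculate the leading coefficient of the growth.
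\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

The obstructions of Wall and Whitehead lie in the low K-groups of integral group rings. For a finite group $G$, these are studied by comparing $\Z G$ with $\Q G$ \cite{Oliver}. In higher degrees, Kuku proved that $\K_n(\Z G)$ is finitely generated and that
\[
\SK_n(\Z G)=\ker\big(\K_n(\Z G)\to\K_n(\Q G)\big)
\]
is finite \cite{Kuku}. These theorems do not say how large the groups are, or which features of $G$ they reflect.

Topological cyclic homology gives access to this question. Geisser--Hesselholt showed that it measures the $p$-primary difference between $\Z G$ and a maximal order \cite{GH}, and L\"uck--Reich--Rognes--Varisco showed that it is assembled from cyclic subgroups \cite{LRRV}. Calculations have been confined to special groups. Over a finite field of characteristic $p$, they cover cyclic groups \cite{Madsen}, the $p$-isolated groups with Sylow subgroups of order $p$ treated by Vogeli \cite{Vogeli}, and the elementary abelian groups and relatives of $\SL_2(\F_q)$ treated by Moselle \cite{Moselle}. Over $\Z$, Land--Tamme and Krause--Nikolaus determined the failure of excision for $\Z C_p$ \cite{LT}, using a calculation of Bay\i nd\i r--Moulinos \cite{BM}.

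In this paper, we treat all finite groups over $\Z$, at the price of working in large degrees.

\begin{notation*}
Throughout, $G$ is a finite group, $p$ is a prime, and $k$ is a finite field of characteristic $p$. The \emph{$p$-rank} of $G$ is the largest $r$ with $C_p^r\leq G$. We put $\SK_n(\Z G;\Z_p)=\SK_n(\Z G)\otimes\Z_p$, and we write $\SK_n(\Z_pG;\Z_p)$ for the kernel of
\[
\kappa_n\colon\K_n(\Z_pG;\Z_p)\to\K_n(\Q_pG;\Z_p).
\]
The \emph{length} $\ell(A)$ of a finite abelian $p$-group is $\log_p|A|$. A sequence $a_n\geq0$ \emph{grows like $n^r$} if
\begin{itemize}
\item $a_n=O(n^r)$, and
\item there are $c,w>0$ such that $\max_{n\leq j\leq n+w}a_j\geq cn^r$ for all large $n$.
\end{itemize}
All constants, and the meaning of ``large,'' may depend on $G$, $p$ and $k$.
\end{notation*}

\begin{maintheorem}\label{thm:growth}
If $G$ has $p$-rank $r\geq1$, then each of the following grows like $n^r$:
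\begin{enumerate}
\item the dimension of $\K_n(\Z G)/p$,
\item the lengths of $\SK_n(\Z G;\Z_p)$ and of $\SK_n(\Z_pG;\Z_p)$,
\item the length of $\K_n(kG;\Z_p)$.
\end{enumerate}
\end{maintheorem}

The maximum over a window of degrees cannot be dropped, since $\K_n(kC_p;\Z_p)$ vanishes for even $n>0$. When $p$ does not divide $|G|$, the sequence in (a) is bounded (Lemma~\ref{lem:arith}). Hence the abstract groups $\K_*(\Z G)$ determine the $p$-rank of $G$ for every $p$, just as the groups $H^*(G;\F_p)$ do by Quillen's theorem \cite{Quillen}. Part (b) also shows that $\SK_n(\Z G)$ has unbounded order for every nontrivial finite group. By contrast, Soul\'e proved that $\SK_n$ vanishes for rings of integers.

Our other two general theorems concern the image of $\kappa_n$. Its global counterpart is the group
\[
\Cl_n(G)=\ker\big(\K_n(\Z G;\Z_p)\to\K_n(\Z[1/p]G;\Z_p)\times\K_n(\Z_pG;\Z_p)\big),
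\]
a version at $p$ of the higher class groups of Kolster--Laubenbacher \cite{KL}.

\begin{maintheorem}\label{thm:even}
Let $G$ be any finite group and let $n$ be large. The torsion subgroup of $\K_n(\Q_pG;\Z_p)$ lifts isomorphically along $\kappa_n$, and there is an abstract isomorphism
\[
\K_n(\Z_pG;\Z_p)\cong\K_n(\Q_pG;\Z_p)\oplus\SK_n(\Z_pG;\Z_p).
\]
If $n$ is also even, then $\kappa_n$ is split surjective, $\K_n(\Z G;\Z_p)\to\K_n(\Z[1/p]G;\Z_p)$ is surjective, and $\Cl_{n-1}(G)=0$.
\end{maintheorem}

\begin{maintheorem}\label{thm:odd}
The following conditions are equivalent:
\begin{enumerate}
\item $G$ has no element of order $p^2$,
\item $\kappa_n$ is surjective for all large $n$,
\item $\Cl_n(G)=0$ for all large $n$.
\end{enumerate}
If they hold, then for all large $n$,
\[
\K_n(\Z G;\Z_p)\cong\K_n(\Z[1/p]G;\Z_p)\oplus\SK_n(\Z_pG;\Z_p).
\]
If they fail and $p$ is odd, then the lengths of $\coker\kappa_n$ for large odd $n$, and of $\Cl_n(G)$ for large $n\equiv2\pmod4$, lie between two positive multiples of $n$.
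\end{maintheorem}

We do not make the thresholds in these theorems explicit, and we do not determine the isomorphism type of $\SK_n$.

\subsection{Overview of key ideas}

\subsubsection{Singular K-theory}

Vogeli observed that the cofiber of the Cartan map $\K(kG)\to\G(kG)$ is a ring, namely the K-theory of the stable module category \cite{Vogeli}. We apply this idea to $\Z_pG$. The resulting ring $S(G)$ has homotopy groups of unbounded exponent. However, a theorem of Bhatt--Clausen--Mathew \cite{BCM} shows that it is $K(1)$-acyclic, so $v_1$ is nilpotent on $S(G)/p$. Consequently, the size of $S(G)$ can be measured with coefficients in a finite complex of type $2$. Antieau--Krause--Nikolaus studied the analogous nilpotence of $v_1$ for $\Z/p^n$, along with the vanishing of its large even K-groups \cite{AKN}.

\subsubsection{The proof of Theorem~\ref{thm:growth}}

We filter $\TC(\Z_pG)$ using the components of the free loop space of $BG$, as in \cite{Madsen,HN,Moselle}. With suitable type $2$ coefficients, Connes' operator on $\THH_*(\Z)$ is exact in large degrees. This is a concrete form of the canonical vanishing of Hahn--Wilson \cite{HW}. It bounds every layer of the filtration by $O(n^r)$. It also produces on the order of $n^r$ independent classes which are detected by the trace to $\THH$.

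\subsubsection{The proofs of Theorems~\ref{thm:even} and~\ref{thm:odd}}

The source of the map $\G(\Z_pG)\to S(G)$ is eventually $v_1$-periodic, while $v_1$ is nilpotent on the target. We deduce that the map is divisible by $p^{\epsilon n}$ above degree $n$. It therefore vanishes wherever its source or target has small exponent. For the converse in Theorem~\ref{thm:odd}, we use a higher-degree form of the logarithm of Oliver and Taylor \cite{Oliver}, built from the work of B\"okstedt--Hsiang--Madsen \cite{BHM}.

\subsubsection{Applications}

In Section~\ref{sec:ex}, we sharpen Theorem~\ref{thm:growth} for a class of groups which includes those of \cite{Moselle} with $p$ odd and rank at least two. The additional input is the description of $\THH(\Z)$ by Devalapurkar--Raksit \cite{DR}.

\begin{maintheorem}\label{thm:sharp}
Let $p$ be odd, and suppose a Sylow $p$-subgroup $E$ of $G$ is elementary abelian of rank $r\geq2$. Let $h$ be the number of conjugacy classes of $C_G(E)/E$. Then
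\[
\ell\big(\SK_n(\Z G;\Z_p)\big)=\frac{(p^r-1)\,h}{4p\,|N_G(E):C_G(E)|}\cdot\frac{n^r}{r!}+O(n^{r-1}).
\]
\end{maintheorem}

\section{Singular K-theory of $p$-adic group rings}\label{sec:sing}

This section introduces the ring $S(G)$ and reduces the study of $\SK_n$ to counting generators of its homotopy groups.

From now on, all spectra are $p$-completed, and we omit the coefficients $\Z_p$. We write $\gen A=\dim A/p$ for the number of generators of a finitely generated $\Z_p$-module $A$. The groups $\K_n(\Z G)$ and $\K_n(\Z[1/p]G)$ are finitely generated before completion for $n\geq1$ \cite{Kuku}; the second ring arises by inverting $p$ in an order which is maximal at $p$. For these rings, completion is therefore tensor product with $\Z_p$.

\subsection{The Cartan cofiber sequence}

The bounded derived category of $\Z_pG$ is symmetric monoidal under $\otimes_{\Z_p}$, and the perfect complexes form a thick ideal. The quotient $\stmod(\Z_pG)$ is thus symmetric monoidal. The endomorphism ring of its unit is the Tate spectrum $\Z_p^{tG}$. We put
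\[
S(G)=\K(\stmod(\Z_pG)),\qquad S_n(G)=\pi_nS(G).
\]
This is a commutative ring spectrum, and there is a cofiber sequence
\[
\K(\Z_pG)\to\G(\Z_pG)\xrightarrow{f}S(G).
\]

By d\'evissage and Quillen's calculation for finite fields, $\G(\F_pG)$ is concentrated in degree zero. So $\G_n(\Z_pG)\cong\K_n(\Q_pG)$ for $n\geq2$. Moreover, the square formed by $\Z G$, $\Z[1/p]G$, $\Z_pG$ and $\Q_pG$ becomes cartesian in nonconnective K-theory. For $n\geq2$, we obtain exact sequences
\begin{gather}
\K_{n+1}(\Q_pG)\xrightarrow{f}S_{n+1}(G)\to\K_n(\Z_pG)\xrightarrow{\kappa_n}\K_n(\Q_pG)\xrightarrow{f}S_n(G),\label{eq:local}\\
\K_{n+1}(\Z[1/p]G)\to S_{n+1}(G)\to\K_n(\Z G)\to\K_n(\Z[1/p]G)\to S_n(G).\label{eq:global}
\end{gather}
The outer maps in \eqref{eq:global} factor through $f$, already on $2$-connective covers of spectra. The same square gives
\begin{equation}\label{eq:Cl}
\Cl_n(G)\cong\coker\big(\K_{n+1}(\Z[1/p]G)\oplus\K_{n+1}(\Z_pG)\to\K_{n+1}(\Q_pG)\big).
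\end{equation}

Let $v$ denote Adams' $v_1$-self map of $\bS/p$.

\begin{lemma}\label{lem:arith}
\begin{enumerate}
\item The map $v$ acts bijectively on $\pi_n(\K(\Q_pG)/p)$ for large $n$.
\item The $\Z_p$-modules $\K_n(\Q_pG)$ and $\K_n(\Z[1/p]G)$ have $O(1)$ generators. So does $\K_n(\Z G)$ if $p\nmid|G|$.
\item For $n\geq2$, the torsion subgroup of $\K_n(\Q_pG)$ has exponent $O(n)$. It is the whole group if $n$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Quillen, the K-theory of an Azumaya algebra is a summand of the K-theory of its Severi--Brauer scheme. The Quillen--Lichtenbaum theorem \cite{RO,CM} says that mod $p$ K-theory agrees with its $K(1)$-localization in large degrees, for schemes of finite type over a $p$-adic field or over $\Z[1/p]$. This proves (a). It also proves (b) for $\Q_pG$ and for $\Z[1/(p|G|)]G$, since the mod $p$ K-groups of these rings are finite and eventually periodic.

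Let $\mathfrak M$ be a maximal order containing $\Z[1/p]G$. The localization sequence compares $\K(\mathfrak M)$ with $\K(\Z[1/(p|G|)]G)$, with an error given by the K-theory of finitely many finite fields. Mod $p$ K-theory satisfies excision and nil-invariance for $\Z[1/p]$-algebras \cite{Weibel81}. So the conductor square compares $\K(\Z[1/p]G)$ with $\K(\mathfrak M)$, with an error of the same kind. This proves (b) for $\Z[1/p]G$. If $p\nmid|G|$, then $S(G)=0$, and \eqref{eq:global} applies.

For a $p$-adic field $F$, the group $\K_{2i}(F)$ is cyclic of order $w_i$ for $i\geq1$, and $\K_{2i-1}(F)\cong\Z_p^{[F:\Q_p]}\oplus\Z/w_i$ for $i\geq2$. Here $w_i=|H^0(F,\Q_p/\Z_p(i))|=O(i)$ \cite[\S VI.7]{Kbook}. For a central simple $F$-algebra, the kernel of base change to a splitting field is killed by the degree of that field. This proves (c).
\end{proof}

\begin{proposition}\label{prop:nil}
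Some power of $v$ induces the null map on $S(G)/p$.
\end{proposition}

\begin{proof}
For any ring $A$, the map $\K(A)\to\K(A[1/p])$ is a $K(1)$-equivalence \cite[Theorem 1.1]{BCM}. So is the map $\G(\Z_pG)\to\K(\Q_pG)$. Hence $S(G)$ is $K(1)$-acyclic. By the telescope conjecture at height one, proved by Mahowald and Miller, $v^{-1}S(G)/p=0$. By compactness of $\bS/p$, the composite of some power of $v$ with the unit $\bS/p\to S(G)/p$ is null. Its extension to a map of $S(G)$-modules is then null as well.
\end{proof}

\subsection{The loop space filtration}

Let $R$ be $\Z_p$ or $k$, and put $T=\THH(R)$. The trace gives $\K_n(RG)\cong\TC_n(RG)$ for $n\geq0$ \cite{HM}. There is an equivalence of cyclotomic spectra
\[
\THH(RG)\simeq T\otimes X_+,\qquad X=LBG=\coprod_{[g]}X_g,\qquad X_g\simeq BC_G(g).
\]
Here the space $X$ carries an action of the circle $\bT=\R/\Z$ and a Frobenius lift, which sends $X_g$ to $X_{g^p}$ \cite[\S IV.3]{NS}. The homotopy orbit space $(X_g)_{h\bT}$ is the classifying space of
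\[
\Gamma_g=(C_G(g)\times\R)/\langle(g,-1)\rangle,
\]
and its map to $B\bT$ is induced by the projection $\Gamma_g\to\R/\Z$. We let $\Gamma_g$ act on $T$ through this projection.

Let $X^{(j)}$ be the union of those $X_g$ for which the order of $g$ has $p$-part $p^j$. The unions $X^{(0)}\sqcup\dots\sqcup X^{(j)}$ are preserved by the Frobenius lift. They define a finite filtration $F_0\to F_1\to\cdots$ of $\TC(RG)$.

\begin{proposition}\label{prop:filt}
\begin{enumerate}
\item For $j\geq1$, we have
\[
F_j/F_{j-1}\simeq\Sigma(T\otimes X^{(j)}_+)_{h\bT}\simeq\bigoplus_{X_g\subseteq X^{(j)}}\Sigma T_{h\Gamma_g}.
\]
The composite $F_j\to\TC(RG)\to\THH(RG)\to T\otimes X^{(j)}_+$ is the projection to $F_j/F_{j-1}$ followed by the circle transfer.
\item We have $F_0\simeq\bigoplus_{(C)}(N_C)_{hW_G(C)}$. Here $C$ runs over the conjugacy classes of cyclic subgroups of order prime to $p$, $W_G(C)=N_G(C)/C$, and $N_C$ is a summand of $\TC(RC)$.
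\end{enumerate}
\end{proposition}

\begin{proof}
For $j\geq1$, the induced Frobenius lift on the quotient $X^{(j)}_+$ is constant. For a connective cyclotomic spectrum $Y$ with zero Frobenius, $\TC(Y)$ is the fiber of the canonical map $Y^{h\bT}\to Y^{t\bT}$. This fiber is $\Sigma Y_{h\bT}$, and its map to $Y$ is the transfer. This proves (a).

Let $C$ be cyclic of order prime to $p$, and let $L_C\subseteq LBC$ be the union of the components of its generators. Both $L_C$ and its complement are preserved by the Frobenius lift, so $N_C=\TC(T\otimes L_{C+})$ is a summand of $\TC(RC)$. The group $W_G(C)$ acts on $BC=EG/C$. The space $(L_C)_{hW_G(C)}$ is the homotopy orbit space of $N_G(C)$ acting on the set of generators of $C$. It thus maps by an equivalence to the union of those $X_g$ with $\langle g\rangle$ conjugate to $C$. Part (b) follows, because $\TC/p$ commutes with colimits of connective cyclotomic spectra \cite[Theorem G]{CMM}.
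\end{proof}

In particular, each $\K_n(RG)$ is a finitely generated $\Z_p$-module. By \eqref{eq:local}, so is $S_n(G)$ for $n\geq3$.

\subsection{Induction from cyclic subgroups}

\begin{lemma}\label{lem:catalan}
Let $B$ be a differential graded $\Z$-algebra, and let $a>0$ be an integer which vanishes in $H_0(B)$. There is a derived map of differential graded algebras $\Z/a^2\to B$.
\end{lemma}

\begin{proof}
Consider the free algebra on classes $x_j$ of degree $2j+1$, for $j\geq0$, with
\[
dx_0=a^2,\qquad dx_j=\sum_{s+t=j-1}x_sx_t\quad(j\geq1).
\]
It maps to the Koszul complex $\Lambda(x_0)\simeq\Z/a^2$. Filter both by giving $x_j$ weight $j+1$. On associated graded algebras, this map is the cobar resolution of an exterior algebra, so it is a quasi-isomorphism.

Choose $y\in B_1$ with $dy=a$. Then $d(y^{2j+1})=ay^{2j}$. The assignment $x_j\mapsto c_jay^{2j+1}$ commutes with $d$, where $c_0=1$ and $c_j=\sum_{s+t=j-1}c_sc_t$ are the Catalan numbers.
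\end{proof}

\begin{proposition}\label{prop:cyclic}
Let $C$ be cyclic. For $n\geq3$, the group $S_n(C)$ is finite of length $O(n)$. If $p^2\nmid|C|$, it has exponent $O(n)$.
\end{proposition}

\begin{proof}
Write $C=C'\times P$, with $P$ the Sylow $p$-subgroup. We may assume $P\neq1$.

We first bound the image of $f$. Write $\Q_pC$ as a product of fields, with rings of integers $\cO_j$. For $n\geq2$, the group $\K_n(\Q_pC)$ is the sum of the $\K_n(\cO_j)$. On $\K(\cO_j)$, the map $f$ is induced by the ring map from $\cO_j$ to the endomorphisms of $\cO_j$ in $\stmod(\Z_pC)$. These endomorphisms form an algebra over $\Z_p^{tC}$, so the ring map extends over $\cO_j\otimes_{\Z_p}\Z_p^{tC}$. As $|P|=0$ in $\pi_0\Z_p^{tC}$, Lemma~\ref{lem:catalan} shows that it factors through $\cO_j/|P|^2$.

For a $p$-adic ring of integers $\cO$ with uniformizer $\varpi$ and residue field $\F_q$, and for large $i$, the group $\K_{2i}(\cO/\varpi^b)$ vanishes and $\K_{2i-1}(\cO/\varpi^b)$ has $p$-part of order $q^{i(b-1)}$ \cite[\S5]{AKN}. So the image of $f$ in $S_n(C)$ is finite of length $O(n)$.

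Next, we bound the torsion of $\K_n(\Z_pC)$ using Proposition~\ref{prop:filt}. The bottom layer is $\TC(\Z_pC')\otimes BP_+$. For $n\geq2$, its $n$th homotopy group has rank $|C'|$ or $0$ as $n$ is odd or even. Its torsion has length $O(n)$, by Lemma~\ref{lem:arith} and the Atiyah--Hirzebruch spectral sequence.

For any other layer, write $g=c^e$, where $c$ generates $C$ and $e$ divides $|C|$. The element $(c,-1/e)$ generates a subgroup $D\leq\Gamma_g$ of order $e$. This subgroup injects into $\bT$, and $\Gamma_g/D$ is a circle. If $p^s$ is the $p$-part of $e$, there is a cofiber sequence
\[
T_{hD}\to\TR^{s+1}(\Z)\to\TR^s(\Z).
\]
For $i\geq1$, Angeltveit--Gerhardt--Hesselholt show that $\TR^s_{2i}(\Z)=0$ and that $\TR^s_{2i-1}(\Z)$ has length $s(s-1)/2+s\,v_p(i)$ \cite[Theorem B]{AGH}. Thus $\pi_0T_{hD}=\Z_p$ and $\sum_{1\leq b\leq n}\ell(\pi_bT_{hD})=O(n)$. By the spectral sequence for the circle $\Gamma_g/D$, the group $\pi_n\Sigma T_{h\Gamma_g}$ has torsion of length $O(n)$, and has rank $1$ or $0$ as $n$ is odd or even.

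By parity, the boundary maps between layers have finite image in degrees $n\geq2$. So the torsion of $\K_n(\Z_pC)$ has length $O(n)$, and this group has the same rank as $\K_n(\Q_pC)$. Since $\kappa_n$ has finite cokernel, its kernel is torsion. The first claim now follows from \eqref{eq:local}.

Finally, suppose $|P|=p$. The ring $\Z_pC$ is a product of rings $W[P]$, where $W$ is the ring of Witt vectors of a finite field $k'$. The module $W$ generates $\stmod(W[P])$, and its endomorphism ring is $W^{tP}\simeq\THH(k')[t^{-1}]$, with $|t|=2$ \cite[\S IV.4]{NS}. The fiber of $\K(\THH(k'))\to\K(W^{tP})$ is $\K(k')\simeq\Z_p$ \cite{BarwickLawson}. By \cite[Theorem 1.2]{BM}, $\K_{2i}(\THH(k'))=0$ for $i\geq1$, and $\K_{2i+1}(\THH(k'))$ is the group of big Witt vectors of length $i$ over $k'$. That group has exponent at most $pi$.
\end{proof}

\begin{corollary}\label{cor:artin}
Let $G$ be any finite group and let $n\geq3$.
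\begin{enumerate}
\item The group $S_n(G)$ is finite. Any subquotient with $a$ generators has length $O(a+n)$.
\item If $G$ has no element of order $p^2$, then $S_n(G)$ has exponent $O(n)$.
\item The maps from $S_{n+1}(G)$ to $\SK_n(\Z_pG)$ and to $\SK_n(\Z G)$ have kernels and cokernels with $O(1)$ generators and length $O(n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Swan showed that $|G|^2\in\G_0(\Z G)$ is a sum of classes induced from cyclic subgroups \cite{Swan}. By the projection formula, $|G|^2S_n(G)$ lies in the sum of the images of the groups $S_n(C)$, for $C\leq G$ cyclic. With Proposition~\ref{prop:cyclic}, this gives (a) and (b).

The kernels in (c) have $O(1)$ generators by \eqref{eq:local}, \eqref{eq:global} and Lemma~\ref{lem:arith}, so (a) applies to them. The first map is onto. The cokernel of the second embeds in $\SK_n(\Z[1/p]G)$, the $p$-part of the kernel of the uncompleted map to $\K_n(\Q G)$. This group has $O(1)$ generators. By Swan's theorem, it remains to bound its length when $G$ is cyclic. In that case, the K-groups of the maximal order inject into those of $\Q G$ by Soul\'e's theorem \cite[\S V.6]{Kbook}. The conductor square then exhibits $\SK_n(\Z[1/p]G)$ as a quotient of $\K_{n+1}$ of a fixed product of finite fields, which has length $O(n)$.
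\end{proof}

\section{Growth}\label{sec:growth}

We now prove Theorem~\ref{thm:growth}. Throughout this section, $G$ has $p$-rank $r\geq1$, the ring $R$ is $\Z_p$ or $k$, and $H_*$ is mod $p$ homology. We use the following consequences of the Evens--Venkov theorem and Quillen's theorem \cite{Quillen}. If a finite group $H$ has $p$-rank at most $r$ and $A$ is a finite $\Z_pH$-module, then $H_n(H;A)$ has length $O(n^{r-1})$. If $H$ has $p$-rank exactly $r$, then $\sum_{b\leq n}\dim H_b(BH)\geq cn^r$ for some $c>0$.

\subsection{Connes' operator}

We choose a finite spectrum $V$ as follows. For $R=k$, take $V=\bS/p$. For $R=\Z_p$, take the Smith--Toda complex $V(1)$ if $p$ is odd, and a complex whose cohomology is the subalgebra $A(1)$ of the Steenrod algebra if $p=2$ \cite{DM}. For $R=\Z_p$, the complex $V$ thus has type $2$, and $H_*V$ is free over the exterior algebra $E(Q_0,Q_1)$.

Put $M=T\otimes V$. For a spectrum $Y$ with circle action, let $d\colon\Sigma Y\to Y$ be Connes' operator, the composite of $\Sigma Y\to\Sigma Y_{h\bT}$ with the transfer. It satisfies $d^2=\eta d$. Since $\eta$ acts by zero on $\Z$-module spectra, $d$ is a differential on the homotopy groups of $M$ and of its tensor products.

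\begin{lemma}\label{lem:M}
The spectrum $M$ is a sum of shifts of $H\F_p$. The dimensions of the groups $\pi_nM$ are bounded, and $\pi_{2pj}M\neq0$ for all $j\geq0$. The homology of $(\pi_*M,d)$ has finite total dimension.
\end{lemma}

\begin{proof}
The $\Z$-module $H\Z\otimes V$ is a sum of shifts of $H\F_p$, and $T$ is a $\Z$-module. This gives the first claim, and it identifies $\pi_*M$ with the comodule primitives in $H_*T\otimes H_*V$. We use B\"okstedt's calculation of $H_*T$ in the form given in \cite[\S5]{AR}. The operator $d$ is a derivation of $H_*T$ and a map of comodules.

For $R=k$, the ring $H_*T$ is polynomial over $H_*(Hk)$ on the primitive class $u=d\bar\tau_0$. (For $p=2$, read $\bar\xi_1$ for $\bar\tau_0$.) So $\pi_*M$ is free over $k[u]$ on classes $1$ and $\epsilon$ with $d\epsilon=\pm u$, and the claims follow.

For $R=\Z_p$, put $B=H_*(H\Z)$. Then
\[
H_*T=B\otimes E(\lambda)\otimes\F_p[\mu],\qquad d\bar\xi_1=\lambda,\quad d\bar\tau_1=\mu,\quad d\lambda=d\mu=0,
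\]
with $|\lambda|=2p-1$ and $|\mu|=2p$. (For $p=2$, read $\bar\xi_1^2$ and $\bar\xi_2$ for $\bar\xi_1$ and $\bar\tau_1$.) The class $\lambda$ is primitive, and $\mu$ is primitive modulo $\lambda$.

Let $N=\pi_*(H\Z\otimes V)$ be the space of primitives in the cofree comodule $B\otimes H_*V$. The counit of $B$ identifies $N$ with the kernel of $Q_0$ on $H_*V$. Filtering by the ideal $(\lambda)$, we get an exact sequence of complexes
\[
0\to\lambda\cdot N[\mu]\to\pi_*M\to N[\mu]\to0.
\]
This proves the claims about dimensions.

The space $N$ lies in degrees at most $2p-1$ for odd $p$, and at most $5$ for $p=2$. So its elements involve no generators of $B$ other than $\bar\xi_1$ and $\bar\tau_1$. Modulo $\lambda$, the operator $d$ therefore acts on $N$ as $\mu\,\partial/\partial\bar\tau_1$. Under the identification $N=\ker Q_0$, this is $\pm\mu Q_1$. Since $H_*V$ is free over $E(Q_0,Q_1)$, the operator $Q_1$ is exact on $N$. Hence the homology of $N[\mu]$ is concentrated on $\mu^0$, and is finite-dimensional.
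\end{proof}

\begin{lemma}\label{lem:component}
Let $g\in G$, and put $Y=M\otimes X_{g+}$.
\begin{enumerate}
\item The length of $\pi_n(Y_{h\bT})$ is $O(n^r)$.
\item If $C_G(g)$ has $p$-rank $r$, then the rank of $d\colon\pi_{n-1}Y\to\pi_nY$ grows like $n^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonequivariant splitting of $M$ gives $\pi_*Y\cong\pi_*M\otimes H_*X_g$. In degree $n$, this has dimension $O(n^r)$.

We claim that the homology of $(\pi_*Y,d)$ has dimension $O(n^{r-1})$ in degree $n$. As $\eta$ acts by zero, $d$ is the sum of the maps induced by Connes' operators on $M$ and on $\Sigma^\infty_+X_g$. Filter $\pi_*Y$ by the degree in $\pi_*M$. The second summand of $d$ preserves this degree. The first is a matrix of stable cohomology operations, so it raises the degree by at least one. Its component raising the degree by exactly one is induced by $d$ on $\pi_*M$. The resulting spectral sequence thus has second page
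\[
H(\pi_*M,d)\otimes H(H_*X_g,d),
\]
and the claim follows from Lemma~\ref{lem:M}.

The homotopy orbit spectral sequence has $E^2_{2s,t}=\pi_tY$, and its $d^2$-differential is $d$. On the next page, the column $s=0$ has dimension $O(n^r)$ in total degree $n$. Each of the other $O(n)$ columns has dimension $O(n^{r-1})$ there. This proves (a).

Under the hypothesis of (b), Lemma~\ref{lem:M} gives
\[
\sum_{j=n}^{n+2p-1}\dim\pi_jY\geq\sum_{b\leq n}\dim H_bX_g\geq cn^r.
\]
By the claim, $\dim\pi_jY$ is the sum of the ranks of $d$ into and out of degree $j$, up to $O(j^{r-1})$. This proves (b).
\end{proof}

\begin{proposition}\label{prop:V}
The length of $\pi_n(F_0\otimes V)$ is $O(n^{r-1})$, and the length of $\pi_n(\TC(RG)\otimes V)$ grows like $n^r$.
\end{proposition}

\begin{proof}
Let $C$ be cyclic of order prime to $p$. The spectrum $\TC(RC)\otimes V$ has only finitely many nonzero homotopy groups, all finite. For $R=k$ this is Quillen's calculation. For $R=\Z_p$ it follows from Lemma~\ref{lem:arith}(a) and the thick subcategory theorem \cite{HS}. Since $W_G(C)$ has $p$-rank at most $r$, the first claim follows from Proposition~\ref{prop:filt}(b). The upper bound in the second claim then follows from Proposition~\ref{prop:filt}(a) and Lemma~\ref{lem:component}(a).

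For the lower bound, choose $g\neq1$ in an elementary abelian $p$-subgroup of rank $r$. By Proposition~\ref{prop:filt}(a), the composite
\[
\pi_n(F_1\otimes V)\to\pi_n(\TC(RG)\otimes V)\to\pi_n(M\otimes X_{g+})
\]
also factors as
\[
\pi_n(F_1\otimes V)\to\pi_n\Sigma(M\otimes X_{g+})_{h\bT}\xrightarrow{\trf}\pi_n(M\otimes X_{g+}).
\]
In the second factorization, the cokernel of the first map has length at most $\ell(\pi_{n-1}(F_0\otimes V))=O(n^{r-1})$. The image of the transfer contains the image of $d$. Now apply Lemma~\ref{lem:component}(b).
\end{proof}

\subsection{Consequences for K-groups}

Suppose a spectrum $A$ lies in the thick subcategory generated by a spectrum $A'$ with finite homotopy groups. Then there are constants $c,w$ such that
\begin{equation}\label{eq:thick}
\ell(\pi_nA)\leq c\sum_{|j-n|\leq w}\ell(\pi_jA')\qquad\text{for all }n.
\end{equation}
If a power $v^N$ is null on $A/p$, then $A/p$ is a retract of $A\otimes\bS/(p,v^N)$. By the thick subcategory theorem, $A/p$ and $A\otimes V$ then generate the same thick subcategory, for any $V$ of type $2$.

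\begin{proof}[Proof of Theorem~\ref{thm:growth}]
First take $R=\Z_p$. By Lemma~\ref{lem:arith}(a), the spectrum $\G(\Z_pG)\otimes V$ is bounded above. Hence, for large $n$,
\[
\pi_{n+1}(S(G)\otimes V)\cong\pi_n(\TC(\Z_pG)\otimes V).
\]
Propositions~\ref{prop:nil} and~\ref{prop:V}, together with \eqref{eq:thick}, show that $\ell(\pi_n(S(G)/p))$ grows like $n^r$. For $n\geq4$, this length is $\gen S_n(G)+\gen S_{n-1}(G)$. So $\gen S_n(G)$ grows like $n^r$.

By \eqref{eq:global} and Lemma~\ref{lem:arith}(b), we have $\gen\K_n(\Z G)=\gen S_{n+1}(G)+O(1)$. This proves (a). By Corollary~\ref{cor:artin}, each of the two groups in (b) has $\gen S_{n+1}(G)+O(1)$ generators and has length $O(n^r)$. This proves (b).

Now take $R=k$. Proposition~\ref{prop:V} says that $\gen\K_n(kG)$ grows like $n^r$. For $n>0$, the group $\K_n(kG)$ is $\pi_{n+1}$ of the ring spectrum $\K(\stmod(kG))$ \cite{Vogeli}. In that ring, $\pi_0$ is the cokernel of the Cartan map, which is killed by $|G|$ \cite[\S16.1]{Serre}. So $\K_n(kG)$ has bounded exponent, and (c) follows.
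\end{proof}

\section{The Cartan map in large degrees}\label{sec:cartan}

In this section, we prove Theorems~\ref{thm:even} and~\ref{thm:odd}. The surjectivity statements come from a divisibility property of $f$. The failure of surjectivity comes from an explicit linear functional on $\K_{2i+1}(\Q_pG)$.

\subsection{Divisibility}

Write $Y=\G(\Z_pG)$ and $Y_n=\tau_{\geq n}Y$.

\begin{proposition}\label{prop:div}
There is an $\epsilon>0$ such that, for large $n$, the restriction of $f$ to $Y_n$ is divisible by $p^{\lfloor\epsilon n\rfloor}$ in the group $[Y_n,S(G)]$.
\end{proposition}

\begin{proof}
Replace $v$ by a power which is null on $S(G)/p$, and let $b$ be its degree. By Lemma~\ref{lem:arith}(a), there is an $a$ such that $v\colon\pi_j(Y/p)\to\pi_{j+b}(Y/p)$ is bijective for $j\geq a$.

Let $n\geq a$, and let $h\colon Y_n\to S(G)$ be any map. The map $v\colon\Sigma^bY_n/p\to Y_n/p$ is an equivalence on $(n+b+1)$-connective covers. So $Y_{n+b+1}\to Y_n\to Y_n/p$ factors through $v$. Since $h/p$ commutes with $v$, the composite
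\[
Y_{n+b+1}\to Y_n\xrightarrow{h}S(G)\to S(G)/p
\]
is null. That is, the restriction of $h$ to $Y_{n+b+1}$ equals $ph'$ for some map $h'$. We may apply the same argument to $h'$. By induction, the restriction of $f$ to $Y_{a+s(b+1)}$ is divisible by $p^s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Let $x\in\pi_nY=\K_n(\Q_pG)$ have finite order $p^e$. By Lemma~\ref{lem:arith}(c), $e=O(\log n)$. Extend $x$ to a map $\bar x\colon\Sigma^n\bS/p^e\to Y_n$. The identity of $\bS/p^e$ is killed by $p^{e+1}$, so Proposition~\ref{prop:div} gives $f\bar x=0$ for large $n$. Thus $\bar x$ lifts to $\K(\Z_pG)$, and $x$ lifts to an element of order $p^e$. Doing this for the generators in a cyclic decomposition, we lift the torsion subgroup isomorphically.

The image of $\kappa_n$ therefore contains the torsion subgroup, and it has finite index by Corollary~\ref{cor:artin}(a). So it is abstractly isomorphic to $\K_n(\Q_pG)$, and $\kappa_n$ splits over it.

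For even $n$, the group $\K_n(\Q_pG)$ is torsion. Hence $\kappa_n$ is split surjective and $f$ vanishes on $\pi_n$. The remaining claims follow from \eqref{eq:global} and \eqref{eq:Cl}.
\end{proof}

\begin{proposition}\label{prop:expp}
Suppose $G$ has no element of order $p^2$. For large $n$, the map $\kappa_n$ is surjective, $S_{n+1}(G)\cong\SK_n(\Z_pG)$, and
\[
\K_n(\Z G)\cong\K_n(\Z[1/p]G)\oplus S_{n+1}(G).
\]
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:artin}(b), the groups $S_n(G)$ and $S_{n+1}(G)$ have exponent $O(n)$. So $[Y_n,\tau_{\leq n+1}S(G)]$ has exponent $O(n^2)$. By Proposition~\ref{prop:div}, the composite $Y_n\to S(G)\to\tau_{\leq n+1}S(G)$ is null for large $n$. The first two claims follow from \eqref{eq:local}. For the third, $\K_n(\Z G)$ is $\pi_n$ of the fiber of
\[
\tau_{\geq n}\K(\Z[1/p]G)\to Y_n\to\tau_{\leq n+1}S(G),
\]
and this composite is null.
\end{proof}

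\subsection{Elements of order $p^2$}

Let $P$ be cyclic of order $p^m$ with $m\geq1$, and let $i\geq1$. The top layer of the filtration of $\TC(\Z_pP)$ comes from the components of the generators of $P$. Project to this layer, truncate $T\to H\Z_p$, and map each component to a point. We obtain
\[
\TC(\Z_pP)\to\Sigma(T\otimes X^{(m)}_+)_{h\bT}\to\Sigma H\Z_p\otimes B\bT_+.
\]
On $\pi_{2i+1}$, this is a homomorphism $L_P\colon\K_{2i+1}(\Z_pP)\to\Z_p$. Since $\kappa_{2i+1}$ is a rational isomorphism, it extends uniquely to
\[
L_P\colon\K_{2i+1}(\Q_pP)\to\Q_p.
\]
It has three properties.
\begin{enumerate}[label=(\roman*)]
\item It vanishes on classes induced from proper subgroups, since these subgroups contain no generator of $P$.
\item For a surjection $q\colon P\to P'$ with $P'\neq1$, we have $L_P=L_{P'}q_*$. Indeed, an element generates $P$ exactly when its image generates $P'$. In particular, $L_P$ is invariant under automorphisms of $P$.
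\item It sends $\K_{2i+1}(\Z_pP)$ into $p^{mi}\Z_p$. Indeed, for a generator $g$, the map $\Gamma_g=\R/p^m\Z\to\bT$ induces multiplication by $p^{mi}$ on $H_{2i}(\CP;\Z)$.
\end{enumerate}

\begin{lemma}\label{lem:class}
Put $\gamma=1+p$. There is a class $z\in\K_{2i+1}(\Z_pC_p)$ with $L_{C_p}(z)=\pm(\gamma^{i+1}-1)\,i!\,p^i$.
\end{lemma}

\begin{proof}
Let $g$ generate $C_p$. Then $X_g$ is the total space of a principal circle bundle $\mathcal E\to B\Gamma_g=\CP$, and $\mathcal E\simeq BC_p$. Let $\beta\in\pi_2\Sigma^\infty_+\CP$ be the bottom class of the reduced summand. Its $i$th power under the Pontryagin product has Hurewicz image $i!$ times a generator. We first show that the transfer $\trf\colon\Sigma\Sigma^\infty_+\CP\to\Sigma^\infty_+\mathcal E$ kills $(\gamma^{i+1}-1)\beta^i$.

Consider the covering $\pi\colon\mathcal E\to\mathcal E/C_\gamma$, and let $\trf'$ be the transfer of the circle bundle $\mathcal E/C_\gamma\to\CP$. Then $\trf$ is $\trf'$ followed by the transfer of $\pi$. The transfer of $\pi$ followed by $\pi$ is multiplication by a stable cohomotopy class pulled back from $BC_\gamma$. This class is $\gamma$ after $p$-completion, so $\pi\circ\trf=\gamma\,\trf'$.

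The bundle $\mathcal E/C_\gamma$ is the pullback of $\mathcal E$ along the $\gamma$th power map $[\gamma]$ of $\CP$. The resulting bundle map $h\colon\mathcal E/C_\gamma\to\mathcal E$ satisfies $h\circ\trf'=\trf\circ[\gamma]$. The self-map $h\pi$ of $BC_p$ multiplies the fundamental group by $\gamma$, so it is homotopic to the identity. Therefore
\[
\trf=\gamma\,\trf\circ[\gamma].
\]
As $[\gamma]_*\beta^i=\gamma^i\beta^i$, the transfer kills $(\gamma^{i+1}-1)\beta^i$.

By \cite{BHM}, or \cite[Proposition IV.3.4]{NS}, the spectrum $\TC(\bS[C_p])$ is the pullback of
\[
\Sigma\Sigma^\infty_+X_{h\bT}\xrightarrow{\trf}\Sigma^\infty_+X\xleftarrow{1-\psi}\Sigma^\infty_+X,
\]
where $\psi$ is the $p$th power map on loops. This square is natural for spectra with Frobenius lifts. So $(\gamma^{i+1}-1)\beta^i$, placed in the component of $g$, lifts to $\TC_{2i+1}(\bS[C_p])$. The image $z$ of such a lift in $\TC_{2i+1}(\Z_pC_p)$ has the stated value, by the degree calculation in (iii).
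\end{proof}

\begin{proposition}\label{prop:fail}
Suppose $G$ has an element of order $p^m$, with $m\geq2$. There is a constant $c$ such that, for all $i\geq1$, the cokernel of $\kappa_{2i+1}$ has an element of order at least $p^{e(i)}$, where
\[
e(i)=(m-1)i-v_p(i!)-v_p(i+1)-c.
\]
For odd $i$, the same holds for $\Cl_{2i}(G)$.
\end{proposition}

\begin{proof}
Choose a cyclic subgroup $P\leq G$ of order $p^m$, and put $L=L_P\circ\Res^G_P$. By (iii), $L$ sends $\K_{2i+1}(\Z_pG)$ into $p^{mi}\Z_p$. It thus induces a homomorphism $\coker\kappa_{2i+1}\to\Q_p/p^{mi}\Z_p$.

Choose a surjection $q\colon P\to C_p$. It exhibits $\Q_pC_p$ as a direct factor of $\Q_pP$. So there is a class $y\in\K_{2i+1}(\Q_pP)$ with $q_*y=\kappa_{2i+1}(z)$, where $z$ is as in Lemma~\ref{lem:class}. The double coset formula, together with (i) and (ii), gives
\[
L(\Ind_P^Gy)=|N_G(P):P|\,L_P(y)=\pm|N_G(P):P|\,(\gamma^{i+1}-1)\,i!\,p^i.
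\]
Since $v_p(\gamma^{i+1}-1)\leq v_p(i+1)+2$, this proves the first claim.

By (ii), the restriction of $L$ to $\K_{2i+1}(\Z[1/p]G)$ factors through the coinvariants of $\mathrm{Aut}(C_p)$ on $\K_{2i+1}(\Z[1/p]C_p)\otimes\Q$. These coinvariants are two copies of $\K_{2i+1}(\Z)\otimes\Q$, which vanishes for odd $i$ by Borel's theorem. For such $i$, the homomorphism above therefore factors through the cokernel \eqref{eq:Cl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Proposition~\ref{prop:expp} shows that (a) implies (b) and the displayed splitting. By \eqref{eq:Cl}, (b) implies (c).

Suppose (a) fails, and apply Proposition~\ref{prop:fail} with $m=2$. If $p$ is odd, then $v_p(i!)\leq i/2$, so $e(i)\geq i/3$ for large $i$. If $p=2$, take $i=2^s-3$ with $s\geq3$. Then $i-v_2(i!)=s-1$ and $v_2(i+1)=1$, so $e(i)$ is unbounded along this sequence of odd integers. In both cases (c) fails.

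This also gives the lower bounds in the last assertion. For the upper bounds, $\coker\kappa_n$ is a subgroup of $S_n(G)$ with $O(1)$ generators, so it has length $O(n)$ by Corollary~\ref{cor:artin}(a). The group $\Cl_{n-1}(G)$ is a quotient of it.
\end{proof}

\begin{remark}
Corollary I of the preprint \cite{BL} asserts that $\K(\Z C_{p^m})$ is a pullback of $\K(\Z C_{p^{m-1}})$ and $\K(\Z[\zeta_{p^m}])$ over $\K(\F_p[t])$, with $|t|=2$, for every $m\geq1$. For $m\geq2$, this is incompatible with Proposition~\ref{prop:fail}. The discrepancy is already visible in low degrees, since the corner of the relevant Milnor square is $\F_pC_{p^{m-1}}$ rather than $\F_p$. We make no use of that statement.
\end{remark}

\section{Examples}\label{sec:ex}

We first prove Theorem~\ref{thm:sharp}, and then apply our results to several families of groups.

\subsection{Elementary abelian Sylow subgroups}

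In this subsection, $G$, $E$, $p$ and $r$ are as in Theorem~\ref{thm:sharp}, and $T=\THH(\Z_p)$.

\begin{lemma}\label{lem:trivial}
Let $g\in G$ have order divisible by $p$. Then $C_G(g)=C_p\times H_g$ for a subgroup $H_g$, and
\[
T_{h\Gamma_g}\simeq T\otimes\CP_+\otimes BH_{g+}.
\]
\end{lemma}

\begin{proof}
Devalapurkar--Raksit identify $T$ with $\tau_{\geq0}(j^{tC_p})$ \cite{DR}. Here $j$ is the connective image-of-$J$ spectrum with trivial circle action, and the circle acts on the Tate construction as $\bT/C_p$. The pullback of the fibration $B\bT\to B(\bT/C_p)$ along itself is the projection $B\bT\times BC_p\to B\bT$. By base change, the action on $T$ becomes trivial after restriction along the $p$-fold cover of the circle.

Write $g=us$, with $u$ of order $p$ and $s$ of order $m$ prime to $p$. The central subgroup $\langle u\rangle$ of $C_G(g)$ has a complement in a Sylow $p$-subgroup. By Gasch\"utz's theorem it has a complement $H_g$ in $C_G(g)$, and $s\in H_g$. The natural map $H_g\times\R/pm\Z\to\Gamma_g$ is onto, with kernel of order $m$. It therefore induces an equivalence on homotopy orbits of $T$. Its source acts on $T$ through the $pm$-fold cover of $\bT$, hence trivially.
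\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Put $\Wh=\TC(\Z_pG)/F_0$. By Proposition~\ref{prop:filt}, this is the sum of the spectra $\Sigma T_{h\Gamma_g}$ over the classes of elements of order divisible by $p$. By Lemma~\ref{lem:trivial}, it is a $\Z$-module. Let $A_n$ be the torsion subgroup of $\pi_n\Wh$. We calculate $\ell(A_n)$ and then compare it with $\ell(S_{n+1}(G))$.

Since $\pi_{2j-1}T=\Z_p/j$, the summand $T\otimes\CP_+$ of $T_{h\Gamma_g}$ contributes torsion of length $O(n)$. Let $\Pi_g(z)$ be the mod $p$ Poincar\'e series of $BH_g$. The reduced $p$-adic homology of $BH_g$ is killed by $p$, by transfer to a Sylow subgroup, and has Poincar\'e series $(\Pi_g(z)-1)/(1+z)$. The homotopy groups of the complementary summand $T\otimes\CP_+\otimes BH_g$ are therefore $\F_p$-vector spaces, with Poincar\'e series
\begin{equation}\label{eq:series}
\frac{1+z^{2p-1}}{1-z^{2p}}\cdot\frac1{1-z^2}\cdot\frac{\Pi_g(z)-1}{1+z}.
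\end{equation}
In particular, $pA_n$ has length $O(n)$.

Let $W_g$ be the group of automorphisms that $H_g$ induces on its Sylow $p$-subgroup. It has order prime to $p$, and the cohomology of $H_g$ is the ring of $W_g$-invariants in the cohomology of that abelian subgroup. Molien's formula, with eigenvalues lifted to $\mathbb C$, gives
\[
\Pi_g(z)=\frac1{|W_g|}\sum_{w\in W_g}\frac{\det(1+zw)}{\det(1-z^2w)}.
\]
This has poles of order at most $r-1$, and none at $z=-1$. So all poles of \eqref{eq:series} have order at most $r$, except possibly at $z=1$. That pole has order $r+1$ exactly when $g$ centralizes a Sylow $p$-subgroup of $G$. Its leading term is then $(4p|W_g|)^{-1}(1-z)^{-r-1}$. Hence
\[
\ell(A_n)=\frac{n^r}{4p\,r!}\sum_{[g]}\frac1{|W_g|}+O(n^{r-1}),
\]
where the sum is over the classes of elements of order divisible by $p$ which meet $C_G(E)$.

By Sylow's theorem, these classes correspond to the orbits of $N_G(E)/C_G(E)$ on the set of $C_G(E)$-classes of such elements. The stabilizer of the class of $g$ is isomorphic to $W_g$. The group $C_G(E)$ is the product of $E$ and a group of order prime to $p$, so this set has $(p^r-1)h$ elements. The sum is thus $(p^r-1)h/|N_G(E):C_G(E)|$.

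Let $\Phi$ be the fiber of the composite $\Sigma^{-1}S(G)\to\K(\Z_pG)\to\Wh$. The map $v$ is null on $\Wh/p$, so it is nilpotent on $\Phi/p$ by Proposition~\ref{prop:nil}. In large degrees, $\Phi\otimes V$ has the same homotopy groups as $F_0\otimes V$. By Proposition~\ref{prop:V} and \eqref{eq:thick}, $\pi_n\Phi$ has $O(n^{r-1})$ generators. The same then holds for the kernel and cokernel of $S_{n+1}(G)\to A_n$. The kernel has length $O(n^{r-1})$ by Corollary~\ref{cor:artin}(a), since $r\geq2$. So does the cokernel, because $pA_n$ has length $O(n)$. Corollary~\ref{cor:artin}(c) completes the proof.
\end{proof}

\begin{example}
Let $q=p^r$, with $p$ odd and $r\geq2$. For $G=\SL_2(\F_q)$, we have $h=2$ and $|N_G(E):C_G(E)|=(q-1)/2$. So
\[
\ell\big(\SK_n(\Z[\SL_2(\F_q)];\Z_p)\big)=\frac{n^r}{p\,r!}+O(n^{r-1}).
\]
For $\GL_2(\F_q)$, the leading coefficient is $(q-1)/(4p\,r!)$. The ratios $(p^r-1)h/|N_G(E):C_G(E)|$, here $4$ and $q-1$, are the constants which occur in Moselle's calculation over $k$ \cite{Moselle}.
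\end{example}

\begin{example}
For $G=A_6$ and $p=3$, the Sylow subgroup $C_3^2$ is self-centralizing, with Weyl group $C_4$. The $3$-part of $\SK_n(\Z A_6)$ thus has order $3^{n^2/12+O(n)}$.
\end{example}

\subsection{Other Sylow subgroups}

\begin{example}
The symmetric group $\Sigma_m$ has $p$-rank $\lfloor m/p\rfloor$. For $m\geq p$, the dimension of $\K_n(\Z\Sigma_m)/p$ therefore grows like $n^{\lfloor m/p\rfloor}$. The map $\kappa_n$ is surjective for all large $n$ exactly when $m<p^2$.
\end{example}

\begin{example}
At $p=2$, the length of $\SK_n(\Z G;\Z_2)$ grows like $n$ for the quaternion group of order $8$, and like $n^2$ for the dihedral group of order $8$. For both groups, $\Cl_n(G)$ vanishes in large odd degrees and has unbounded order in even degrees. More generally, a finite group has periodic cohomology exactly when $\dim\K_n(\Z G)/p=O(n)$ for every prime $p$.
\end{example}

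\end{document}
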